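\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ii}{\mathrm i}

\begin{document}
\title{Non-unique tangent maps for $p$-harmonic and double phase minimizers with analytic target}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of L.~Simon, a minimizing harmonic map into a real analytic manifold has a unique tangent map at a singular point as soon as one of its tangent maps is regular outside the origin. We show that this is false for $p$-harmonic maps, for every $p\neq2$ close to $2$. We construct a real analytic metric on a sphere and a minimizer with a single singular point whose tangent maps are regular outside the origin and fill a closed curve. The same happens for double phase energies and for the analytic integrand $(1+|Du|^2)^{p/2}$. The cause is a non-real exponent of the $p$-Laplacian system at a critical point of a solution.
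\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the behaviour of manifold constrained minimizers at their singular points. We deal with the functionals
\begin{equation}\label{F}
W^{1,p}(\Omega,\Sp^{N-1})\ni v\mapsto \mathcal F(v,\Omega):=\int_\Omega\Phi(|Dv|_{\mathfrak h})\,dX\;,
\end{equation}
where $\Omega\subset\R^n$ is open, $\mathfrak h$ is a Riemannian metric on the sphere, and
\begin{equation}\label{Phi}
\Phi(s):=\frac1p(\varsigma^2+s^2)^{p/2}+\frac a{p_0}(\varsigma^2+s^2)^{p_0/2}\;,\qquad 1<p_0<p\;,\quad \varsigma,a\ge0\;.
\end{equation}
The main case is $\varsigma=a=0$, which gives minimizing $p$-harmonic maps. For $\varsigma=0<a$ we have a double phase energy with constant coefficient, in which $p$ denotes the larger exponent.

Minimizers are regular outside a small closed set. This is due to Schoen \& Uhlenbeck \cite{SU} for the Dirichlet energy, to Hardt \& Lin \cite{HL}, Luckhaus \cite{Lu} and Fuchs \cite{Fu} for the $p$-energy, and to De Filippis \& Mingione \cite{DM} for sphere valued double phase problems. The next task is to describe a minimizer $u$ near a singular point, say the origin. One looks at the \emph{tangent maps}, that is, the limits of $u(\rho_i\,\cdot)$ along sequences $\rho_i\to0$. The singularity has an asymptotic shape exactly when the limit does not depend on the sequence.

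For $p=2$ the basic result is Simon's theorem \cite{S1,S2}: \emph{if the target is real analytic and one tangent map is smooth outside the origin, then it is the only tangent map}. It rests on a {\L}ojasiewicz inequality for the energy of maps defined on $\Sp^{n-1}$; see \cite{CP} for a recent proof and \cite{CY} for biharmonic maps. Analyticity cannot be dropped. White \cite{W1} gave a counterexample with a $C^\infty$ target, and Hirsch \cite{Hi} extended it to minimizing $p$-harmonic maps for all $p>1$. In these examples the oscillation that prevents convergence is built into the metric.

Whether Simon's theorem holds for $p\ne2$ has, to our knowledge, remained open. The expectation that it does is recorded in \cite{Hi}; see \cite{HLW} for special singularities. The obstacle is that the $p$-energy degenerates where the gradient of the tangent map vanishes. We show that this obstacle cannot be removed.

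\subsection{Non-uniqueness of tangent maps}
\begin{theorem}\label{main}
There exist integers $n,N$ and a number $\gamma_0\in(0,1/2)$ with the following property. Let $0<|p-2|<\gamma_0$. Then there are a real analytic metric $\mathfrak h$ on $\Sp^{N-1}$ and a closed curve of pairwise distinct, non-constant, $0$-homogeneous maps
$$\varphi_\theta\in C^2(\R^n\setminus\{0\},\Sp^{N-1})\;,\qquad\theta\in\R/2\pi\mathbb Z\;,$$
such that, for every integrand \eqref{Phi} with $2-\gamma_0<p_0<p$, there are a ball $B_R\subset\R^n$ and a map $u\in W^{1,p}(B_R,\Sp^{N-1})$ satisfying:
\begin{itemize}
\item $\mathcal F(u,B_R)\le\mathcal F(v,B_R)$ for all $v\in W^{1,p}(B_R,\Sp^{N-1})$ having the same trace as $u$;
\item $u\in C^1(B_R\setminus\{0\})$ and $|Du(X)|\le c/|X|$;
\item the tangent maps of $u$ at the origin are exactly the maps $\varphi_\theta$.
\end{itemize}
The rescaled maps converge to the tangent maps in $C^1_{\rm loc}(\R^n\setminus\{0\})$.
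\end{theorem}

Thus $p=2$ is isolated among the exponents for which Simon's theorem holds. Removing the degeneracy from the integrand does not help: for $\varsigma=1$, $a=0$ all the data are real analytic and the Euler--Lagrange system is nowhere degenerate.

\begin{remark}
The dimensions $n,N$ are large and the metric is not the round one. We make no claim about exponents far from $2$, or about harmonic maps whose tangent maps have non-isolated singularities.
\end{remark}

\subsection{Complex exponents for the $p$-Laplacian system}
An analytic metric cannot contain the oscillation of White's example, so the equation has to produce it. This is the role of the next result. We write $\gamma:=p-2$, and $\Gamma:=\{\pm1\}^j$ is the group of sign changes of the coordinates of $\R^j$.

\begin{theorem}\label{flat}
There are an integer $j\ge12$ and a Euclidean space $\mathbb V$ with an orthogonal action of $\Gamma$ such that the following holds for $p$ close to $2$. There exist $\Gamma$-equivariant maps $U_p\colon\R^j\to\mathbb V$ and $V_p\colon\R^j\to\mathbb V\otimes\C$, smooth outside the origin and homogeneous of degrees $\lambda\in\R$ and $\mu\in\C$, such that in $\R^j\setminus\{0\}$ we have $DU_p\ne0$ and
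\begin{equation}\label{flateq}
\dv(|DU_p|^\gamma DU_p)=0\;,\qquad
\dv\Big(|DU_p|^\gamma\Big[DV_p+\gamma\frac{DU_p\cdot DV_p}{|DU_p|^2}DU_p\Big]\Big)=0\;.
\end{equation}
There is $c_p\in\C$ such that
\begin{equation}\label{cubic}
\frac1{3!}\frac{d^3}{d\tau^3}\Big|_{\tau=0}\int_{\Sp^{j-1}}\frac1p\,|DU_p+\tau\re(bDV_p)|^p=\re(c_pb^3)\qquad\text{for all }b\in\C\;.
\end{equation}
As $p\to2$ we have $U_p\to U_2$ and $V_p\to V_2$ in $C^3(\Sp^{j-1})$, and
\begin{equation}\label{exps}
\lambda=j+10+O(\gamma)\;,\qquad\mu=4+O(\gamma)\;,\qquad\lim_{p\to2}\frac{\im\mu}\gamma\ne0\;,\qquad\lim_{p\to2}\frac{c_p}\gamma\ne0\;,
\end{equation}
both limits being finite.
\end{theorem}

For harmonic functions all homogeneities are integers, and for planar $p$-harmonic functions the expansion of Iwaniec \& Manfredi \cite{IM} contains only real exponents. Homogeneous solutions with an isolated critical point in higher dimensions are constructed in \cite{ACP,BBDS,KS}, and expansions around $p=2$ are used in \cite{ACP,KS}. The new point in Theorem \ref{flat} is that $\im\mu\ne0$. We obtain it from a solution that has a cyclic symmetry but lacks the corresponding reflections.

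\subsection{Overview of the paper}
Section \ref{notation} fixes the notation. Section \ref{basic} contains a minimality criterion, based on Hardy's inequality as in J\"ager \& Kaul \cite{JK}, and the linear estimates. Theorem \ref{flat} is proved in Section \ref{secflat}. In Section \ref{seclink} we construct a $p$-harmonic map from $\Sp^{n-1}$ into an analytic manifold which behaves like $U_p$ near its critical set, together with a variation of the metric which excites the mode $V_p$. Varying the metric to gain transversality is an idea familiar from \cite{W2}.

Theorem \ref{main} is proved in Section \ref{secmain}. A perturbation $\re(bV_p)$ is smaller than $U_p$ only at distances from the critical set larger than a length $\eps$, which is a power of $|b|$. Cutting off the cubic term \eqref{cubic} at that length leaves in the energy a term proportional to
$$\eps^{j+p(\lambda-1)}\cos\big(3\arg b+3\im\mu\log\eps+{\rm const}\big)\;.$$
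All larger terms are analytic and can be cancelled by correcting the metric. What remains is a spiral, which plays the role of the non-analytic function in \cite{W1,Hi}. A topological argument in the spirit of Wa\.zewski \cite{Wa} and Browder \cite{Br} gives a solution that follows it.

\section{Notation}\label{notation}
The letter $c$ stands for a constant that may change from line to line. Products of complex vectors and matrices are bilinear. We put $w(s):=\Phi'(s)/s$. Since $|p-2|,|p_0-2|<1/2$, we have
\begin{equation}\label{w}
|sw'(s)|\le w(s)/2\;.
\end{equation}
With $\lambda,\mu$ as in Theorem \ref{flat}, we set
\begin{equation}\label{numbers}
\lambda_0:=j+10\;,\qquad\ell:=\lambda-\re\mu\;,\qquad E:=j+p(\lambda-1)\;,\qquad z:=E-3(\lambda-\mu)\;.
\end{equation}
At $p=2$ we have $\ell=j+6$, $E=3j+18$ and $z=0$. By \eqref{exps}, both $|z|$ and $|c_p|$ are comparable to $|\gamma|$.

Points of $\R^n$ are written $X=(x,y)\in\R^j\times\R^{n-j}$, and
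$$S:=\Sp^{n-1}\;,\qquad r:=|x|/|X|\;,\qquad\Sigma:=S\cap\{r=0\}\;.$$
Apart from competitors, all maps on $S$ or on $\R\times S$ depend on the point of $S$ only through $x$ and are $\Gamma$-equivariant. Target metrics are $\Gamma$-invariant. We regard $U_p$ and $V_p$ also as maps on $S$. The measure on $S$ is normalized so that it reads $(1-r^2)^{(n-j-2)/2}dx$.

For $i=0,2$, the space $\mathcal C^i_\beta$ consists of the maps in $C^{i,1/2}_{\rm loc}(S\setminus\Sigma)$ whose scale invariant $C^{i,1/2}$-norm on $\{\rho/2\le r\le\rho\}$ is at most $c\rho^\beta$ for all $\rho\le1$. On the cylinder we use the norm
$$\|f\|_*:=\sup_{P\in\R\times(S\setminus\Sigma)}\Big(\frac1{|B_{r(P)/2}(P)|}\int_{B_{r(P)/2}(P)}|f|^{2n}\Big)^{1/(2n)}\;.$$

\section{Basic material}\label{basic}
\subsection{A minimality criterion}
\begin{lemma}\label{minimal}
For every $N$ and $\Lambda\ge1$ there is $n_0$ such that the following holds for $n\ge n_0$. Let $\mathfrak h$ satisfy $\mathfrak h\ge1/\Lambda$ and $\|\mathfrak h\|_{C^2}\le\Lambda$ with respect to the round metric. Let $u\in C^1(B_1\setminus\{0\},\Sp^{N-1})$ weakly solve the Euler--Lagrange system of \eqref{F} in $B_1\setminus\{0\}$. Assume that there are $r_1\in(0,1)$, $u_0\in\Sp^{N-1}$ and a positive, continuous, $0$-homogeneous function $\varpi$ on $\{r\ge r_1/2\}$ such that
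\begin{equation}\label{hyp}
\begin{cases}
\ |X||Du|\le\Lambda\sqrt n&\text{in }B_1\setminus\{0\}\\
\ \varpi/2\le|X||Du|\le2\varpi&\text{where }r\ge r_1/2\\
\ |u-u_0|\le\min\big\{1/n,\ \Lambda r_1\inf_{\{r_1/2\le r\le r_1\}}\varpi\big\}&\text{where }r\le r_1\;.
\end{cases}
\end{equation}
Then $u$ minimizes $\mathcal F(\cdot,B_1)$ among all maps in $W^{1,p}(B_1,\Sp^{N-1})$ with the same trace.
\end{lemma}
\begin{proof}
Here $c$ depends only on $N,\Lambda$, and not on $n$. Write $|Dv|_{\mathfrak h}=|\mathsf M(v)Dv|$, where $\mathsf M$ is a $C^2$ matrix field on $\R^N$, invertible on the sphere, with bounds depending on $N,\Lambda$. Put $Z:=\mathsf M(u)Du$ and
$$\mathcal D(\varphi):=w(|Z|)Z\cdot\big[\mathsf M(u)D\varphi+(d\mathsf M(u)\varphi)Du\big]\;.$$
The origin is removable by $\eqref{hyp}_1$. Hence the Euler--Lagrange system says that
\begin{equation}\label{EL}
\int\mathcal D(\varphi)=\int\mathcal D\big((\varphi\cdot u)u\big)\qquad\text{for all }\varphi\in(W^{1,p}_0\cap L^\infty)(B_1,\R^N)\;.
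\end{equation}
Given a competitor $v$, let $\psi:=v-u$, $Z':=\mathsf M(v)Dv-Z$ and
$$I:=w(|Du|)|Du|^2|\psi|^2\;,\qquad J:=w(|Du|)|Du||\psi||Z'|\;,\qquad\mathcal B:=w(|Z|+|Z'|)|Z'|^2\;.$$
We have $|D\psi|\le c|Z'|+c|\psi||Du|$ and $\psi\cdot u=-|\psi|^2/2$. It follows that
$$|w(|Z|)Z\cdot Z'-\mathcal D(\psi)|+|\mathcal D((\psi\cdot u)u)|\le c(I+J)\;.$$
By \eqref{w}, $\Phi(|Z+Z'|)-\Phi(|Z|)-w(|Z|)Z\cdot Z'\ge\mathcal B/c$. Therefore \eqref{EL} gives
\begin{equation}\label{gain}
\mathcal F(v,B_1)-\mathcal F(u,B_1)\ge\frac1c\int\mathcal B-c\int(I+J)\;.
\end{equation}

Where $r\ge r_1/2$, the function $\Theta:=w(\varpi/|X|)\varpi^2/|X|^2$ is comparable to $w(|Du|)|Du|^2$, and $|X|^3\Theta$ increases along rays by \eqref{w}. Integration by parts along rays yields
$$(n-3)\int_{\{r\ge r_1/2\}}\Theta|\psi|^2\le2\int_{\{r\ge r_1/2\}}\Theta|X||\psi||D\psi|\le c\sqrt n\int(I+J)\;.$$
Next, let $\vartheta(r)$ be a cut-off function equal to $1$ for $r\le r_1/2$ and to $0$ for $r\ge r_1$, with $|D\vartheta|\le c/(r_1|X|)$. Test \eqref{EL} with $\varphi=\vartheta^2|\psi|^2(u-u_0)$. Since $(u-u_0)\cdot u=|u-u_0|^2/2$, we obtain from \eqref{hyp}
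$$\int\vartheta^2I\le c\int|u-u_0|\big[\vartheta^2(I+J)+w(|Du|)|Du||\psi|^2|D\vartheta|\big]\le\frac cn\int(I+J)+c\int_{\{r\ge r_1/2\}}I\;.$$
For large $n$ the last two displays imply $\int I\le cn^{-1/2}\int J$.

Finally, $J\le TI+cT^{-1/4}\mathcal B$ for every $T\ge1$. This is clear if $|Z'|\le T|\psi||Du|$. If $T|\psi||Du|<|Z'|\le\sqrt T|Du|$, then $J\le w(|Du|)|Z'|^2/T\le cT^{-3/4}\mathcal B$. If $|Z'|>\sqrt T|Du|$, then $J\le2\Phi'(|Du|)|Z'|\le cT^{-1/4}\mathcal B$. Both estimates use \eqref{w}. Taking $T=n^{1/4}$ we get $\int(I+J)\le cn^{-1/16}\int\mathcal B$, and the lemma follows from \eqref{gain}.
\end{proof}

\subsection{Linear estimates}\label{linear}
Let $L$ be the sum of $\Delta_S$ and smooth lower order terms, acting on vector valued maps. Assume that $L$ is self-adjoint for a smooth fibre metric and commutes with $\Gamma\times O(n-j)$. We use two standard facts; see \cite{LM,MP}.

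\begin{itemize}
\item[(L1)] If $\beta>2$ is not an integer, then $L\colon\mathcal C^2_\beta\to\mathcal C^0_{\beta-2}$ is Fredholm. Its range is the annihilator, for the $L^2$-pairing, of a finite dimensional space of solutions of $LW^*=0$ in $S\setminus\Sigma$. (In the variable $x$ the set $\Sigma$ is a single point, and the indicial roots there are integers.)
\item[(L2)] Let $\Pi$ be the $L^2(S)$-projection onto $\ker L$, and let
$$\mathcal L:=\partial_t^2-(n-2)\partial_t+L\qquad\text{on }\R\times S\;.$$
There is an integral operator $\mathcal G$, commuting with the symmetries, such that $\mathcal L\mathcal Gf=f-\Pi f$. The derivatives of order $i\le2$ of its kernel are bounded by $c\,{\rm dist}(P,P')^{2-n-i}e^{-|t-t'|/c}$. (The decay holds because $s^2-(n-2)s-\nu$ has no purely imaginary root when $\nu\in\R\setminus\{0\}$.)
\end{itemize}

\begin{lemma}\label{cyl}
Let $\eps(t)>0$ be sufficiently small and satisfy $|\dot\eps|\le\eps^2$ on $\R$, and put
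\begin{equation}\label{m}
m(t,r):=\eps^{\lambda-2}\min\{(\eps/r)^{1/2},(\eps/r)^{j-1}\}\;.
\end{equation}
If $\|f/m\|_*\le1$, then $\|\Pi f\|_{L^{2n}((t,t+1)\times S)}\le c\,\eps(t)^{\lambda+j-3}$, and $\psi:=\mathcal Gf$ satisfies
\begin{equation}\label{psi}
|\psi|+(r+\eps)|D\psi|\le c\,\eps^\lambda\Big(\frac\eps{r+\eps}\Big)^{j-3}\;,\qquad\|D^2\psi/m\|_*\le c\;.
\end{equation}
In particular $\psi$ is bounded in $C^{1,1/2}$ and locally in $W^{2,2}$.
\end{lemma}
\begin{proof}
We have $\eps(t')\le\eps(t)e^{|t-t'|\sup\eps}$, so the variation of $\eps$ is absorbed by the decay of the kernel. The function $\rho\mapsto\rho^jm(t,\rho)$ grows at least linearly. Summing over dyadic shells around $\Sigma$ gives the bound on $\Pi f$. It also shows that the mean of $|f|$ on $B_\rho(P)$ is at most $cm(t,\rho)$ when $r/4\le\rho\le1$, where $r=r(P)$. By (L2), the part of $f$ outside $B_{3r/4}(P)$ contributes to $|D^i\psi|$ on $B_{r/2}(P)$ at most
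$$c\sum_{\rho\ {\rm dyadic},\ r/4\le\rho\le1}\rho^{2-i}m(t,\rho)\;.$$
This is at most $c(r+\eps)^{2-i}m(t,r+\eps)$ for $i=0,1$, and at most $cm(t,r)$ for $i=2$. The remaining part of $f$ is treated by H\"older's inequality for $i=0,1$ and by the Calder\'on--Zygmund inequality for $i=2$. The last assertion follows from $m\le r^{-1/2}$ and Morrey's inequality.
\end{proof}

\section{Proof of Theorem \ref{flat}}\label{secflat}
Let $d$ be a large even integer, $j:=3d$ and $g:=d+2$, so that $\lambda_0=3g+4$. Write $x=(x_1,x_2,x_3)\in(\R^d)^3$ and $t_i:=|x_i|^2$, with indices modulo $3$. In this section integrals are over $\Sp^{j-1}$ and derivatives are Euclidean.

Let $\mathcal H_k$ be the space of traceless symmetric $k$-tensors on $\R^d$, identified with the harmonic polynomials of degree $k$. Let $P_k(v)$ be the traceless part of $v^{\otimes k}$, normalized by $|P_k(v)|=|v|^k$. It is a harmonic polynomial, and $|DP_k|^2=k(2k+d-2)|v|^{2k-2}$. Define
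$$A_i:=P_{\lambda_0-1}(x_i)\otimes x_{i+1}\;,\qquad B_i:=P_{g+4}(x_i)\otimes P_g(x_{i+1})\otimes P_g(x_{i+2})\;.$$
Let $\mathbb V$ be the orthogonal sum of the six tensor spaces in which these maps take their values, and put $A:=\sum A_i$, $B:=\sum B_i$. The group $G:=O(d)^3\rtimes\mathbb Z_3$, which contains $\Gamma$, acts orthogonally on $\mathbb V$ so that $A$ and $B$ are equivariant.

Recall that $\mathcal H_a$ does not occur in $\mathcal H_b\otimes\{\text{polynomials of degree }k\}$ if $k<|a-b|$, and occurs once if $k=|a-b|$. Hence $A$ and $B$ span the $G$-equivariant polynomials of degree $\lambda_0$. For $\tau>0$ set $e:=|D(A+\tau B)|^2=e_A+\tau^2e_B$. Here $e_B$ is a symmetric polynomial in $(t_1,t_2,t_3)$ with positive coefficients, while
\begin{equation}\label{eA}
e_A=\sum_i\big[(\lambda_0-1)(2\lambda_0+d-4)\,t_i^{\lambda_0-2}t_{i+1}+d\,t_i^{\lambda_0-1}\big]>0\qquad\text{for }x\ne0\;.
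\end{equation}

\medskip\noindent\emph{Step 1: Balancing the two components.}
Let $\mathbb E_A$ and $\mathbb E_B$ be the averages on $\Sp^{j-1}$ with weights $|A|^2$ and $|B|^2$. We claim that, for large $d$, the analytic function
$$\mathsf d(\tau):=\mathbb E_B\,\Delta\log e-\mathbb E_A\,\Delta\log e$$
changes sign in $(0,\infty)$. Write $e=\sum_\beta c_\beta t^\beta$. At each point, let $\bar\beta_i$ and ${\rm Var}\,\beta_i$ be the mean and the variance of $\beta_i$ for the probabilities $c_\beta t^\beta/e$. On functions of $t$ we have $\Delta=\sum_i4t_i^{-1}[(t_i\partial_i)^2+(d/2-1)t_i\partial_i]$, so that
\begin{equation}\label{dlog}
0\le\Delta\log e=\sum_i\frac4{t_i}\Big[{\rm Var}\,\beta_i+\Big(\frac d2-1\Big)\bar\beta_i\Big]\le cd^2\sum_i\frac1{t_i}\;,
\end{equation}
with $c$ absolute. By dominated convergence, $\mathsf d(0^+)$ and $\mathsf d(\infty)$ are obtained by replacing $e$ with $e_A$ and with $e_B$.

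By cyclic symmetry we may average with the weights $|A_1|^2$ and $|B_1|^2$. Then $t$ has a Dirichlet distribution, with parameters $(\frac d2+\lambda_0-1,\frac d2+1,\frac d2)$ and $(\frac d2+g+4,\frac d2+g,\frac d2+g)$ respectively. As $d\to\infty$ these distributions concentrate at $(\frac79,\frac19,\frac19)$ and at $(\frac13,\frac13,\frac13)$, and the functions $1/t_i$ stay bounded in $L^2$.

All exponents in $e_B$ are $d+O(1)$. Hence $d^{-2}\Delta\log e_B=(2+O(1/d))\sum1/t_i$, and
$$d^{-2}\mathsf d(\infty)\to18-2\big(\tfrac97+18\big)<0\;.$$
For $e_A$, dropping the variances in \eqref{dlog} gives $d^{-2}\Delta\log e_A\ge(6+O(1/d))/\max_it_i$. Near $(\frac79,\frac19,\frac19)$ the two monomials with $i=1$ in \eqref{eA} dominate the others exponentially in $d$, so that $d^{-2}\Delta\log e_A\to6/t_1$ uniformly there. Thus
$$\liminf_{d\to\infty}d^{-2}\mathsf d(0^+)\ge18-\tfrac{54}7>0\;.$$
This proves the claim. We fix $d$ and an isolated zero $\tau_0$ at which $\mathsf d$ changes sign, and we set $U_2:=A+\tau_0B$.

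\medskip\noindent\emph{Step 2: The map $U_p$.}
We solve
$$\Delta U+\gamma D\log|DU|\cdot DU=0$$
with $U$ equivariant under $G$, homogeneous of degree $\lambda$, and equal to $A+\tau B+f$ on the sphere, where $f$ is $L^2$-orthogonal to $A$ and $B$. For $(\lambda,\tau,\gamma)$ near $(\lambda_0,\tau_0,0)$, the implicit function theorem in $C^{3,1/2}$ solves the component of the equation orthogonal to $A,B$, with $f=O(\gamma)$. Integration by parts on the sphere gives
$$\int(D\log\sqrt e\cdot DA)\cdot A=\frac14\int D\log e\cdot D|A|^2=\int\Big(c_*-\frac14\Delta\log e\Big)|A|^2\;,$$
and the same identity holds for $B$, with the same constant $c_*=c_*(j)$. The two remaining equations are therefore
$$\lambda(\lambda+j-2)-\lambda_0(\lambda_0+j-2)+\gamma\Big(c_*-\frac14\mathbb E\,\Delta\log e\Big)=O(\gamma^2)\;,\qquad\mathbb E\in\{\mathbb E_A,\mathbb E_B\}\;.$$
The first one determines $\lambda=\lambda_0+O(\gamma)$ as a smooth function of $(\tau,\gamma)$. Their difference reduces to $\mathsf d(\tau)+O(\gamma)=0$. By the intermediate value theorem this has solutions $\tau(p)\to\tau_0$. This defines $U_p$.

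\medskip\noindent\emph{Step 3: The map $V_p$.}
Let $\zeta:=e^{2\pi\ii/3}$. Let $\mathbb W$ be the natural representation of $G$ on $\mathcal H_g^{\otimes3}\otimes\C$, twisted by a non-trivial character of $\mathbb Z_3$. It occurs exactly once among the $\mathbb V\otimes\C$-valued polynomials of degree $4$. Indeed, the components along $A_i$ would need degree at least $g>4$. The component along $B_i$ must be a harmonic quartic in $x_i$ alone and is unique up to a factor. The character fixes the ratios of the three factors.

We consider $\eqref{flateq}_2$ on $\mu$-homogeneous maps, in the space of $G$-equivariant linear maps from $\mathbb W$ to $C^{3,1/2}(\Sp^{j-1},\mathbb V\otimes\C)$. After division by $|DU_p|^\gamma$, it is an $O(\gamma)$-perturbation of $\Delta_{\Sp^{j-1}}+\mu(\mu+j-2)$, whose kernel at $\mu=4$ is one dimensional. A simple eigenvalue persists, so there is a solution with $\mu=4+O(\gamma)$, at distance $O(\gamma)$ from the unperturbed one.

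Let $Z\in\mathcal H_g$ be the zonal harmonic about the first axis of $\R^d$. We define $V_p$ as the value of this solution at $Z\otimes Z\otimes Z$. As $g$ is even, $V_p$ is $\Gamma$-equivariant. The cyclic shift fixes $U_p$ and multiplies $V_p$ by $\zeta^{\pm1}$. So the left side of \eqref{cubic} is a real cubic form in $b$, invariant under $b\mapsto\zeta b$, and therefore has the stated form.

The component of $V_2$ along $B_i$ is a multiple of $Q(x_i)\otimes Z\otimes Z$, where $Q(v)$ is the projection of $Z\otimes P_4(v)$ onto $\mathcal H_{g+4}$. By equivariance, $P_{g+4}(v)\cdot Q(v)=c'|v|^8Z(v)$ with $c'$ independent of $Z\in\mathcal H_g$. Taking $P_g(v)$ in place of $Z$ shows that $c'\ne0$. Put
$$\mathsf Z:=Z(x_1)Z(x_2)Z(x_3)\;,\qquad\mathsf s_k:=\sum_i\zeta^it_i^k\;.$$
For a suitable choice of the character and of the normalization we then have
\begin{equation}\label{products}
U_2\cdot V_2=\mathsf Z\,\mathsf s_4\;,\qquad DU_2\cdot DV_2=\tfrac12\Delta(U_2\cdot V_2)=4(2g+d+6)\,\mathsf Z\,\mathsf s_3\;.
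\end{equation}

\medskip\noindent\emph{Step 4: Two integrals that do not vanish.}
For $a>b>0$ let $\mathsf D_{a,b}:=\sum_i(t_i^at_{i+1}^b-t_i^bt_{i+1}^a)$. These generalized Vandermonde determinants are antisymmetric. At a point with distinct $t_i$ they are non-zero and all have the same sign. By \eqref{eA}, $e=|DU_2|^2$ is a symmetric function plus a positive multiple of $\mathsf D_{\lambda_0-2,1}$. Pairing each point with its image under the exchange of $x_1$ and $x_2$, we conclude that
\begin{equation}\label{sign}
\int(t_1t_2t_3)^\beta\,\frac{\mathsf D_{a,b}}{e^k}<0\qquad\text{whenever }\beta,k>0\;.
\end{equation}

Multiply the equation for $V_p$ by $|DU_p|^{-\gamma}\overline{V_2}$ and integrate. As $p\to2$ this gives
$$(j+6)\frac{\mu-4}\gamma\int|V_2|^2\to-\int\Big[D\log\sqrt e\cdot DV_2+\dv\Big(\frac{DU_2\cdot DV_2}eDU_2\Big)\Big]\cdot\overline{V_2}\;.$$
The first term on the right is real, because each of the three components of $V_2$ is a constant times a real map. The second integrand equals $\dv\mathsf X-|DU_2\cdot DV_2|^2/e$, where $\mathsf X:=e^{-1}(DU_2\cdot DV_2)(DU_2)^{\rm T}\overline{V_2}$ is homogeneous of degree $7$. Moreover
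$$\int\dv\mathsf X=(j+6)\int\mathsf X\cdot x=(j+6)\lambda_0\int\frac{(DU_2\cdot DV_2)\,\overline{U_2\cdot V_2}}e\;.$$
We have $\im(\mathsf s_3\overline{\mathsf s_4})=\frac{\sqrt3}2\mathsf D_{4,3}$, and the $O(d)^3$-average of $\mathsf Z^2$ is a positive multiple of $(t_1t_2t_3)^g$. So \eqref{products} and \eqref{sign} show that $\im\mu/\gamma$ has a non-zero limit.

The cubic Taylor term of $\frac1p|\mathsf a+\mathsf b|^p$ in $\mathsf b$ is
$$\frac\gamma2|\mathsf a|^{\gamma-2}(\mathsf a\cdot\mathsf b)|\mathsf b|^2+\frac{\gamma(\gamma-2)}6|\mathsf a|^{\gamma-4}(\mathsf a\cdot\mathsf b)^3\;.$$
Therefore
$$\frac{c_p}\gamma\to\frac18\int\frac{(DU_2\cdot DV_2)(DV_2\cdot DV_2)}e-\frac1{12}\int\frac{(DU_2\cdot DV_2)^3}{e^2}\;.$$
The first integral vanishes, since $DV_2\cdot DV_2$ is a sum of functions of a single $x_i$ and $Z$ has zero spherical mean. Since $g$ is even, $\int_{\Sp^{d-1}}Z^3\ne0$, by Dougall's linearization formula for Gegenbauer polynomials \cite[Section 6.8]{AAR}. So the $O(d)^3$-average of $\mathsf Z^3$ is a non-zero multiple of $(t_1t_2t_3)^{3g/2}$. As $\im\mathsf s_3^3=\frac{3\sqrt3}2\mathsf D_{6,3}$, the second integral has non-zero imaginary part by \eqref{sign}. The proof is complete.\qed

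\section{A tangent map with a prescribed degeneracy}\label{seclink}
Fix an odd integer $k_0>\lambda_0+1$. Let $P$ be the analogue on $\R^j$ of the polynomial $P_{k_0}$, with values in $\mathcal H_{k_0}(\R^j)$. It embeds $\Sp^{j-1}$ harmonically into the unit sphere, with energy density $\Lambda_P:=k_0(k_0+j-2)$. Set
$$\R^K:=\mathcal H_{k_0}(\R^j)\oplus\mathbb V\oplus\R^{j^2}\;,$$
with $\Gamma$ acting trivially on the last factor. We identify $\Sp^K$ with $\R^K\cup\{\infty\}$ by stereographic projection.

Let $h$ be a metric on $\Sp^K$ with Christoffel symbols $\mathsf C_h$. Where $D\phi\ne0$, the $p$-harmonic map system for $\phi\colon S\to\R^K$ is
$$\mathcal T_{p,h}(\phi):=\Delta_S\phi+\mathsf C_h(\phi)(D\phi,D\phi)+\gamma D\log|D\phi|_h\cdot D\phi=0\;.$$
For a field $W$, a function $\eta$ and a symmetric tensor $k$ on $\Sp^K$ we put
$$\mathcal A_{p,\phi,h}(W,\eta,k):=\Big(\frac d{ds}\Big|_{s=0}\mathcal T_{p,h+sk}(\phi+sW)\;,\ \ \Delta_S\eta+\gamma D\log|D\phi|_h\cdot D\eta-\frac12\tr\phi^*k\Big)\;.$$
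The Jacobi operator of a harmonic map is the linearization of $\mathcal T_{2,h}$ with respect to the map.

\begin{lemma}\label{base}
There is $\Lambda_0$ such that for all large $n$ there exist a smooth metric $h_*$ on $\Sp^K$, Euclidean near $0$, and a smooth $h_*$-harmonic map $\phi_*\colon S\to\mathcal H_{k_0}(\R^j)\subset\R^K$ with the following properties.
\begin{itemize}
\item[\rm(a)] $h_*\ge1/\Lambda_0$ and $\|h_*\|_{C^2}\le\Lambda_0$. Moreover $|D\phi_*|\le\Lambda_0\sqrt n$, $\phi_*=O(r^{k_0})$, and $D\phi_*\ne0$ outside $\Sigma$.
\item[\rm(b)] The Jacobi operator of $\phi_*$ has no equivariant kernel on $S$.
\item[\rm(c)] There is a finite dimensional space $\mathcal K$ of $\Gamma$-invariant, real analytic, symmetric tensors on $\Sp^K$, vanishing at $0$, such that
$$\mathcal A_{2,\phi_*,h_*}\colon\mathcal C^2_\beta\times\mathcal C^2_\beta\times\mathcal K\to\mathcal C^0_{\beta-2}\times\mathcal C^0_{\beta-2}$$
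is onto for $\beta=9/2$ and for $\beta=\lambda_0+3/4$.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{Step 1: A warped product.}
Let $s:=\sqrt n|x|/|y|$ and $\phi_*:=\alpha(s)P(x/|x|)$. For the metric $d\alpha^2+F(\alpha)g_{\Sp^{K-1}}$ this map is harmonic if
\begin{equation}\label{ode}
s^2\mathcal D_n\alpha=\frac{\Lambda_P}2F'(\alpha)\;,\qquad\mathcal D_n:=\Big(1+\frac{s^2}n\Big)\partial_s^2+\Big(\frac{j-1}s-\frac{n-j-3}ns\Big)\partial_s\;.
\end{equation}
On $[0,1/2]$ let $\alpha=s^{k_0}(1+O(s^2))$ be the regular solution for $F=\alpha^2$. It has $\alpha'>0$, because at a first zero of $\alpha'$ the equation would give $\alpha''>0$. With a fixed cut-off function, continue $\alpha$ so that $\alpha'>0$ everywhere and $\alpha'=\varkappa s^{-3}$ for $s\ge1$. Then $\phi_*$ is smooth on $S$. Now \emph{define} $F$ by \eqref{ode} and $F(0)=0$.

For $s\ge1$, both $\alpha$ and $s^2\mathcal D_n\alpha=\varkappa[(j-4)s^{-2}-1+j/n]$ are affine in $s^{-2}$. So $F$ is a quadratic polynomial there, and it is smooth up to $\alpha(\infty)$. All these functions converge smoothly as $n\to\infty$, and in the limit
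$$\frac{\Lambda_P}2F(\alpha(s))=\frac12s^2\alpha'(s)^2+\int_0^s\big[(j-2)\tilde s-\tilde s^3\big]\alpha'(\tilde s)^2\,d\tilde s\;.$$
The negative part of the integral is at most $\varkappa^2/2$. For a small fixed $\varkappa$ we thus have $F>0$ on $(0,\alpha(\infty)]$, and the metric extends to $\Sp^K$ with bounds independent of $n$. On $S$ we have $|Ds|=\sqrt n(1+s^2/n)$ and $r^2=s^2/(n+s^2)$, and (a) follows.

\smallskip\noindent\emph{Step 2: Tangential Jacobi fields.}
The quotient $S/O(n-j)$ is the hemisphere $\{(x,x_0)\in\Sp^j\colon x_0\ge0\}$, with the round metric $\mathsf g$ and the measure $\nu=x_0^{n-j-1}d{\rm vol}$. The map $\phi_*$ is injective on it, and is an immersion where $0<r<1$. Fix a small ball $\mathcal O$ with closure in the region where all coordinates are positive. We claim the following, for any smooth invariant metric for which $\phi_*$ is harmonic.

\smallskip
\emph{Let $W$ be an equivariant Jacobi field on $S\setminus\Sigma$. If $W=D\phi_*(\mathsf X)$ on $\mathcal O$ for a conformal vector field $\mathsf X$, then $W=0$.}
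\smallskip

Indeed, $\Lie_{\mathsf X}(\mathsf g^{-1}\otimes\nu)=f\,\mathsf g^{-1}\otimes\nu$ for some function $f$. Pulling back the harmonic map system by the flow of $\mathsf X$ shows that the Jacobi operator sends $W$ to $-D\phi_*(\nabla f)$. Hence $f$ is constant. By Liouville's theorem $\mathsf X=\nabla l+\mathsf X'$, where $l$ is a linear function and $\mathsf X'$ is an infinitesimal rotation of $\Sp^j$. A direct computation gives
$$f=(3-n)l+(n-j-1)\,\frac{\partial l/\partial x_0+\mathsf X'(x_0)}{x_0}\;,$$
where $\mathsf X'(x_0)$ is linear in $x$. By analyticity this expression is constant on the open hemisphere. Letting $x_0\to0$ shows that the numerator vanishes, and then $l=0$. So $\mathsf X$ is a rotation of the variable $x$, and $D\phi_*(\mathsf X)$ is a global Jacobi field. By unique continuation \cite{Ar} it equals $W$ on $S\setminus\Sigma$. Equivariance forces $\mathsf X$ to commute with all sign changes, so $\mathsf X=0$.

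\smallskip\noindent\emph{Step 3: Proof of {\rm(b)}.}
We make two small changes of the metric away from $0$. Let $v_1,\dots,v_{j^2}$ be the coordinates of the last factor of $\R^K$; they vanish on the image of $\phi_*$. Choose invariant symmetric tensors $k^i$, supported near $\phi_*(\Gamma\overline{\mathcal O})$, such that the $\phi_*^*k^i$ are trace-free everywhere and span the trace-free symmetric tensors at every point of $\mathcal O$. Add $\delta'\sum v_ik^i$ to the metric. Then $\phi_*$ remains harmonic, and the $v_i$-component of its second fundamental form $\mathrm{II}$ becomes $-\frac{\delta'}2\phi_*^*k^i$.

If a Jacobi field has the form $D\phi_*(\mathsf X)$ on $\mathcal O$, the normal part of the Jacobi equation says that the contraction of $\mathrm{II}$ with $\Lie_{\mathsf X}\mathsf g^{-1}$ vanishes. Thus $\mathsf X$ is conformal. By Step 2, every non-zero equivariant Jacobi field therefore has a non-zero normal component somewhere in $\mathcal O$.

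Next multiply the metric by $1+\delta''\vartheta\,{\rm dist}^2(\cdot,\phi_*(S))$, where $\vartheta\ge0$ is an invariant cut-off function supported near $\phi_*(\Gamma\overline{\mathcal O})$ and positive on it. The map remains harmonic. The Jacobi operator changes by $-\delta''\vartheta|D\phi_*|^2$ times the normal projection. This perturbation is definite on the equivariant kernel, so (b) holds for small $\delta''>0$.

\smallskip\noindent\emph{Step 4: Proof of {\rm(c)}.}
We first allow all smooth invariant tensors $k$ vanishing near $0$. If $\mathcal A$ is not onto, (L1) gives a non-zero pair $(W^*,\eta^*)$, made of a Jacobi field and a harmonic function on $S\setminus\Sigma$, which annihilates every $\mathcal A(0,0,k)$. By symmetrization,
$$\frac d{ds}\Big|_{s=0}\int\tr(\phi_*+sW^*)^*k+\int\eta^*\tr\phi_*^*k=0$$
for all $k$ supported near a point of $\phi_*(\mathcal O)$. Taking $k=fh_*$, with $f$ vanishing on the image, shows that $W^*=D\phi_*(\mathsf X)$ on $\mathcal O$ for some $\mathsf X$. Since $\phi_*^*k$ is locally an arbitrary symmetric tensor, integration by parts then gives $\Lie_{\mathsf X}(\mathsf g^{-1}\otimes\nu)=\eta^*\mathsf g^{-1}\otimes\nu$. By Step 2, $W^*=0$. So $\eta^*$ vanishes on $\mathcal O$, hence everywhere, a contradiction.

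Since the cokernel in (L1) is finite dimensional, finitely many tensors suffice. Surjectivity is an open condition, so they can be replaced by nearby analytic invariant tensors vanishing at $0$.
\end{proof}

\begin{proposition}\label{link}
Let $n$ be as in Lemma \ref{base}. Fix a sufficiently small $\delta>0$ and replace $U_p$ by $\delta U_p$; this does not affect Theorem \ref{flat}. For $p$ close to $2$ there are a metric $h_p$ on $\Sp^K$ with $h_p(0)={\rm Id}$, a map $\phi_p\in C^2(S,\R^K)$ with $|D\phi_p|\ge r^{\lambda-1}/c$, and complex valued $W,\eta$ and $k\in\mathcal K\otimes\C$, such that
\begin{equation}\label{linkeq}
\mathcal T_{p,h_p}(\phi_p)=0\;,\qquad\mathcal A_{p,\phi_p,h_p}(W,\eta,k)=0\qquad\text{in }S\setminus\Sigma\;,
\end{equation}
\begin{equation}\label{linkbd}
\|\phi_p-U_p\|_{\mathcal C^2_{\lambda_0+3/4}}+\|W-V_p\|_{\mathcal C^2_{9/2}}+\|\eta\|_{\mathcal C^2_{9/2}}+|k|\le c\;,
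\end{equation}
with $c$ independent of $p$. The metric $h_p$ is real analytic for $p\ne2$. As $p\to2$, we have $h_p\to h_2$ smoothly and $\phi_p\to\phi_2$ in $C^2$. The pair $(\phi_2,h_2)$ is smooth, is at distance $O(\delta)$ from $(\phi_*,h_*)$ in $C^2$, and has properties {\rm(b)} and {\rm(c)}.
\end{proposition}
\begin{proof}
Let $\beta:=\lambda_0+3/4$. On functions of $x$ we have $\Delta_S=\Delta_x-x_ax_b\partial_{ab}-(n-1)x_a\partial_a$. Hence, with the original $U_2$,
$$(\delta,f,k)\mapsto\mathcal T_{2,h_*+k}(\phi_*+\delta U_2+f)$$
is a smooth map from a neighbourhood of the origin in $\R\times\mathcal C^2_\beta\times\mathcal K$ into $\mathcal C^0_{\beta-2}$. By (c) it has zeros with $(f,k)=O(\delta)$. They define $(\phi_2,h_2)$, and (b), (c) persist for small $\delta$. In a neighbourhood of $\Sigma$ independent of $\delta$, the $\mathbb V$-component of $D\phi_2$ has size at least $\delta r^{\lambda_0-1}/c$. Outside it, $D\phi_2$ is close to $D\phi_*\ne0$. We now fix $\delta$, absorb it into $U_p$, and put $f_2:=\phi_2-U_2\in\mathcal C^2_\beta$.

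For $p\ne2$ choose analytic invariant metrics $\tilde h_p$ with $\tilde h_p(0)={\rm Id}$, converging smoothly to $\tilde h_2:=h_2$. Consider
$$\mathcal R_p(f,k):=\mathcal T_{p,\tilde h_p+k}(U_p+f)$$
for $(f,k)$ in a fixed small neighbourhood of $(f_2,0)$ in $\mathcal C^2_\beta\times\mathcal K$. There $|D(U_p+f)|$ is uniformly comparable to $r^{\lambda-1}$. Subtract from $\mathcal R_p$ the identity $\Delta_xU_p+\gamma D\log|DU_p|\cdot DU_p=0$. What is left of the term containing $\gamma$ is $O(\gamma)$ in $\mathcal C^0_{\beta-2}$, together with its derivative in $(f,k)$. The other terms contain $U_p$ only through quantities that are $O(r^\lambda)$, and these converge in $\mathcal C^0_{\beta-2}$. So $\mathcal R_p\to\mathcal R_2$ in $C^1$. By (c) and the contraction principle, $\mathcal R_p$ has zeros tending to $(f_2,0)$. They define $(\phi_p,h_p)$.

For the same reason $\mathcal A_{p,\phi_p,h_p}\to\mathcal A_{2,\phi_2,h_2}$ in norm on the spaces of weight $9/2$. So these operators have uniformly bounded right inverses. By $\eqref{flateq}_2$, the first component of $\mathcal A_{p,\phi_p,h_p}(V_p,0,0)$ is $O(r^{\re\mu-2+\beta-\lambda})$, with the corresponding H\"older bound. It is therefore bounded in $\mathcal C^0_{5/2}$. Applying the right inverse gives $(W-V_p,\eta,k)$.
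\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}
We first work with the target $\Sp^K\times\mathbb T^2$, where $\mathbb T^2:=\R^2/2\pi\mathbb Z^2$, and pass to a sphere in the last step. The dimension $n$, the number $\delta$ and two small numbers $\rho,b_0>0$ will be fixed there, independently of $p$. We write $\phi:=\phi_p$ and $h:=h_p$.

A small length $\eps\le2\eps_1$ appears throughout. Constants $c$ do not depend on $p,p_0,\eps_1$. We denote by $o(1)$ a quantity which is smaller than any prescribed number, provided that first $\gamma_0$ and then $\eps_1\equiv\eps_1(p)$ are small enough.

\medskip\noindent\emph{Step 1: The metric and the approximate tangent maps.}
For $\xi\in\mathbb T^2$ put
$$\sigma(\xi):=\sin^2\xi_1+\sin^2\xi_2-\rho^2\;,\qquad b(\xi):=b_0\,\sigma(\xi)^{100\lambda_0}(\sin\xi_1+\ii\sin\xi_2)\;.$$
Let $\mathcal Z$ be the closed curve in $\{\sigma=0\}$ that surrounds the origin. On a thin outer collar of $\mathcal Z$ we introduce coordinates $(\eps,\theta)$ by
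$$b=\eps^\ell e^{\ii\theta}\;.$$
There $\sigma\ge\eps^{1/100}/c$. Consequently $|\nabla\eps|\le1$, and on the disc of radius $\eps$ about $\xi$ the derivatives of $b$ of order at most $8$ are bounded by
$$\bar b:=\eps^{\ell-1/10}\;.$$
With $(W,\eta,k)$ from Proposition \ref{link}, define
\begin{equation}\label{H}
H:=(1+q_2(\xi)+q_3(\xi))\,h+\re(b(\xi)k)+d\xi_1^2+d\xi_2^2\;,
\end{equation}
$$\Psi_\xi:=(\phi,\xi)+Y_\xi\;,\qquad Y_\xi:=\re\big(b(\xi)W,\ \nabla b(\xi)\,\eta\big)\;.$$
Here $q_2$ and $q_3$ are a real quadratic and a real cubic form in $(b,\nabla b,\nabla^2b)$, to be chosen in Step 2. Their coefficients will be bounded independently of $p$ and $b_0$. For small $b_0$, then, $H$ is a \emph{real analytic} metric, close to $h+d\xi^2$ in $C^2$.

By the \emph{term of order $i$} of an expression in $H$ and $\Psi_\xi$ we mean the coefficient of $\tau^i$ in its Taylor expansion, after $b,q_2,q_3$ have been replaced by $\tau b,\tau^2q_2,\tau^3q_3$. With this terminology, \eqref{linkeq} says precisely that
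\begin{equation}\label{order01}
\text{the terms of order $0$ and $1$ in }\mathcal T_{p,H}(\Psi_\xi)\text{ vanish.}
\end{equation}
By \eqref{linkbd}, for $i=0,1,2$ we have
\begin{equation}\label{asym}
D^i\phi=D^iU_p+O(r^{\lambda-i+2/5})\;,\qquad D^iY_\xi=\re(bD^iV_p)+O(\bar b\,r^{\re\mu-i+2/5})\;.
\end{equation}
In particular,
\begin{equation}\label{outer}
|D^iY_\xi|\le c\,r^{\lambda-i}\varrho\quad\text{and}\quad\bar b\le\varrho\qquad\text{for }r\ge\eps\;,\qquad\text{where }\varrho:=(\eps/r)^{\ell-1/10}\;.
\end{equation}

\medskip\noindent\emph{Step 2: The energy oscillates.}
Let $\mathcal E(v):=\frac1p\int_S|Dv|_H^p$ and $\mathcal E_0:=\frac1p\int_S|D\phi|_h^p$. Recalling \eqref{numbers}, set
\begin{equation}\label{chi}
\kappa:=|c_p/z|\in[1/c,c]\;,\qquad\chi:=3\theta+3\im\mu\,\log\eps+\arg(-c_p/z)\;.
\end{equation}

\begin{lemma}\label{energy}
The forms $q_2,q_3$ can be chosen so that the following holds. If $\psi\in C^1(S,\R^{K+2})$ satisfies
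\begin{equation}\label{small}
|\psi|+(r+\eps)|D\psi|\le o(1)\,\eps^\lambda\Big(\frac\eps{r+\eps}\Big)^{j-3}\;,
\end{equation}
then
\begin{equation}\label{E0}
\mathcal E(\Psi_\xi+\psi)=\mathcal E_0+\eps^E(\kappa\cos\chi+o(1))\;.
\end{equation}
Moreover, differentiating with $\psi$ held fixed,
\begin{equation}\label{E1}
\eps\partial_\eps\mathcal E(\Psi_\xi+\psi)=\eps^E(3\ell\kappa\cos\chi+o(1))\;,\qquad\partial_\theta\mathcal E(\Psi_\xi+\psi)=\eps^E(-3\kappa\sin\chi+o(1))\;.
\end{equation}
In particular $\Psi_\xi+\psi$ is not a $p$-harmonic map on $S$.
\end{lemma}
\begin{proof}
Let $T_i$ be the term of order $i$ of $\frac1p|D\Psi_\xi|^p_H$. Let $T_i'$ be the term of order $i$ of the first variation of this density in the direction $\psi$. By \eqref{order01},
$$\int_ST_0'=\int_ST_1'=0\;.$$
There are no boundary terms at $\Sigma$, because the fluxes vanish there. Also $\int T_1=0$, because $\phi$ is $p$-harmonic and the equation for $\eta$ implies $\int|D\phi|^\gamma\tr\phi^*k=0$.

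Since $E>2\ell$, the integral $\int T_2$ converges. It equals $\frac p2\mathcal E_0q_2$ plus a quadratic form in $(b,\nabla b)$. We choose $q_2$ so that $\int T_2=0$.

By \eqref{asym}, the term $T_3$, multiplied by the density of the measure, is the sum of three parts. The first is $\frac12q_3|D\phi|^p$ times that density. The second is the cubic Taylor term of $\frac1p|DU_p+\re(bDV_p)|^p$, computed in $\R^j$. By \eqref{cubic} and homogeneity, its integral over $\{|x|=r\}$ is $\re(c_pb^3r^{z-1})$. The third is a cubic form in $(b,\nabla b,\nabla^2b)$ whose coefficients are $O(r^{\re z-j+2/5})$, hence integrable. Since $E=3\ell+\re z$, for every fixed $R\ge1$ we get
$$\int_{\{r>R\eps\}}T_3=\frac p2\mathcal E_0q_3+Q(b,\nabla b,\nabla^2b)-\re\Big(\frac{c_p}zb^3(R\eps)^z\Big)+O(\eps^{E+1/10})\;.$$
Here $Q$ is a cubic form, independent of $R$, whose coefficients are bounded by \eqref{chi}. We choose $q_3$ to cancel it. As $R^z=1+o(1)$, this leaves
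\begin{equation}\label{T3}
\int_{\{r>R\eps\}}T_3=\eps^E(\kappa\cos\chi+o(1))\;.
\end{equation}

It remains to estimate
$$\mathsf R:=\frac1p|D(\Psi_\xi+\psi)|_H^p-T_0-T_1-T_2-T_0'-T_1'\;,$$
whose integral is $\mathcal E(\Psi_\xi+\psi)-\mathcal E_0$. Take $R$ large. For $r>R\eps$ we have $|\psi|+|D\psi|\le r^{\lambda-1}\varrho'$ with $\varrho':=o(1)(\eps/r)^{\lambda+j-3}$. Taylor's formula and \eqref{outer} give
$$|\mathsf R-T_3|\le c\,r^{p(\lambda-1)}(\varrho^4+\varrho'^2)\;.$$
Both $4\ell-2/5$ and $2(\lambda+j-3)$ exceed $E+1$. So the integral of the right side over $\{r>R\eps\}$ is at most $c\eps^E/R$.

For $r\le R\eps$ we rescale $x=\eps\tilde x$. By \eqref{asym} and \eqref{small}, $\eps^{-p(\lambda-1)}\mathsf R$ differs by $o(1)$ from the remainder of the second order Taylor expansion in $\mathsf b$ of
$$\frac1p|\mathsf a+\mathsf b|^p\;,\qquad\mathsf a=DU_p(\tilde x)\;,\quad\mathsf b=\re\big(b\,\eps^{\mu-\lambda}DV_p(\tilde x)\big)\;.$$
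This remainder vanishes identically for $p=2$, and it is $o(1)$ uniformly on $\{|\tilde x|\le R\}$. Note here that $|b\,\eps^{\mu-\lambda}|=1$ and that $|\mathsf a|^\gamma|\mathsf b|^2=O(|\tilde x|^5)$ near the origin. So this region contributes $o(1)\eps^E$. Since $R$ is arbitrary, \eqref{E0} follows.

The fields $\eps\partial_\eps$ and $\partial_\theta$ are bounded on the collar, and they multiply $b$ by $\ell$ and by $\ii$. They therefore preserve the bounds \eqref{asym} and \eqref{outer}. We apply them to the integrand and then split the integral at $r=R\eps$ as before. The estimates of the remainders are unchanged, and in \eqref{T3} the factor $b^3$ is replaced by $3\ell b^3$ and by $3\ii b^3$. This is \eqref{E1}. The two derivatives cannot both vanish, which proves the last assertion.
\end{proof}

\medskip\noindent\emph{Step 3: The system on the cylinder.}
Let $t:=-\log|X|$. From now on $D$ is the gradient on $\R\times S$. Put $\Phi_t(s):=e^{-pt}\Phi(e^ts)$ and $w_t(s):=\Phi_t'(s)/s$. Thus $\Phi_t$ is \eqref{Phi} with $\varsigma,a$ replaced by $\varsigma e^{-t},ae^{-(p-p_0)t}$, and $\partial_t\Phi_t\le0$. Fix $\eps_0<\eps_1$. After a dilation of the domain we may assume that
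\begin{equation}\label{tiny}
\varsigma e^{-t}+ae^{-(p-p_0)t}\le(\eps_0^{-1}+t)^{-10E}\qquad\text{for all }t\ge0\;.
\end{equation}
Until Step 6 we also assume that $\varsigma>0$. The Euler--Lagrange system is $\mathcal N(u):=\mathcal P(u)+\mathcal Q(u)=0$, where
$$\mathcal P(u):=u_{tt}-(n-p)u_t+\Delta_Su+\mathsf C_H(u)(Du,Du)\;,\qquad\mathcal Q(u):=D\log w_t(|Du|_H)\cdot Du\;.$$
The operator $\mathcal Q$ is affine in $D^2u$, with coefficients continuous in $(t,u,Du)$. It has the form
$$\mathcal Q(u)=\gamma_1D\log|Du|_H\cdot Du+\gamma_2u_t\;,\qquad|\gamma_1|+|\gamma_2|\le c\gamma_0\;.$$

Let $L$ be the direct sum of the Jacobi operator of $(\phi_2,h_2)$ and of $\Delta_S$ on $\R^2$. Let $\mathcal L,\mathcal G,\Pi$ be as in (L2). On equivariant maps, $\Pi$ takes the mean of the last two components, by property (b).

Let $\xi(t)$ be a path in the collar such that
\begin{equation}\label{path}
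\eps(0)=\eps_0\;,\qquad\eps(t)\le2\eps_1\;,\qquad\|\dot\xi\|_{W^{1,2n}(t,t+1)}\le c\,\eps(t)^{\lambda+j-3}\;.
\end{equation}
Then $|\dot\eps|\le\eps^2$, and so
\begin{equation}\label{lower}
\eps(t)\ge(\eps_0^{-1}+|t|)^{-1}\;.
\end{equation}
Let $\psi$ satisfy \eqref{psi}, and put $u:=\Psi_{\xi(t)}+\psi$ and $\omega:=(0,\xi)+\psi$. We claim that
\begin{equation}\label{res}
\big\|\mathbf 1_{\{t>0\}}\big(\mathcal N(u)-\mathcal L\omega\big)/m\big\|_*=o(1)\;.
\end{equation}

Set $\mathsf e:=|D^2\omega|+(|\psi|+|D\omega|)/(r+\eps)$. Then $\|\mathsf e/m\|_*\le c$; for the term $\ddot\xi$ we use that $m\ge\eps^{\lambda+j-3}r^{-1/2}$. The derivatives of $Y_{\xi(t)}$ up to the second order that involve $t$ are bounded by $c\bar b\,\mathsf e$. Let $\mathcal P_i$ and $\mathcal Q_i$ be the terms of order $i$ of the two parts of $\mathcal T_{p,H}(\Psi_\xi)$. By \eqref{order01}, $\mathcal P_i+\mathcal Q_i=0$ for $i=0,1$. Since $\mathcal P$ is semilinear and $(\phi,h)\to(\phi_2,h_2)$,
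$$|\mathcal P(u)-\mathcal P_0-\mathcal P_1-\mathcal L\omega|\le o(1)\,\mathsf e+c\bar b^2\;.$$
Here $\bar b^2=o(1)m$, because $2\ell-1/5>\lambda+j-2$.

By \eqref{psi} and \eqref{outer} there is a constant $R_0$ such that $|Du-D\phi|\le|D\phi|/2$ for $r\ge R_0\eps$. In that region $|\gamma_1-\gamma|+|\gamma_2|\le c\eps^{5E}$, by \eqref{tiny} and \eqref{lower}. Taylor's formula then gives
$$|\mathcal Q(u)-\mathcal Q_0-\mathcal Q_1|\le c\gamma_0(r^{\lambda-2}\varrho^2+\mathsf e)+c\eps^{5E}\;,$$
and $r^{\lambda-2}\varrho^2\le m$ by the same inequality between the exponents. For $r\le R_0\eps$ the gradient of $u$ may vanish, but no expansion is needed. By \eqref{asym},
$$|\mathcal Q(u)|+|\mathcal Q_0|+|\mathcal Q_1|\le c\gamma_0(\eps^{\lambda-2}+\mathsf e)\le c\gamma_0(m+\mathsf e)\;.$$
This proves \eqref{res}.

\medskip\noindent\emph{Step 4: A fixed point problem.}
Let $\mathcal X$ be the set of pairs $(v,\hat f)$, with $v\colon\R\to\R^2$ and $\hat f\colon\R\times S\to\R^{K+2}$ equivariant, such that
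$$\sup_t\|v\|_{W^{1,2n}(t,t+1)}\le1\;,\qquad\|\hat f\|_*\le1\;.$$
With the local weak topologies, $\mathcal X$ is convex, compact and metrizable. Let $\xi_s$, $s\in[-\pi,\pi]$, be a continuous arc on which $\eps=\eps_0$ and $\chi=s$. Let $\vartheta(\eps)$ be a standard cut-off function equal to $1$ for $\eps\le\eps_1$ and to $0$ for $\eps\ge2\eps_1$. Given $(s,v,\hat f)$, define in turn
$$\dot\xi=\vartheta(\eps)\eps^{\lambda+j-3}v\;,\quad\xi(0)=\xi_s\;,\qquad\psi:=\mathcal G(m\hat f)\;,\qquad u:=\Psi_\xi+\psi\;,$$
$$f:=\mathbf 1_{\{t>0\}}(\mathcal L\omega-\mathcal N(u))\;,\qquad\mathcal J_s(v,\hat f):=\Big(-\eps(t)^{3-\lambda-j}\int_t^\infty e^{-(n-2)(t'-t)}\Pi f(t')\,dt'\;,\ \frac fm\Big)\;.$$
The path $\xi$ exists for all times and satisfies \eqref{path}. By Lemma \ref{cyl} and \eqref{res}, both components of $\mathcal J_s(v,\hat f)$ have norm $o(1)$. So $\mathcal J_s$ maps $\mathcal X$ into itself. It is jointly continuous in $(s,v,\hat f)$. Indeed, if these converge, then $u$ converges in $C^1_{\rm loc}$ and weakly in $W^{2,2}_{\rm loc}$, and $\mathcal N$ is affine in $D^2u$ with continuous coefficients.

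Let $\mathcal S\subset[-\pi,\pi]\times\mathcal X$ be the compact set of fixed points. For an element of $\mathcal S$, let $t_*\in(0,\infty]$ be the first positive time at which $\eps=\eps_1$. On $(0,t_*)$ we have $\mathcal L\psi=f-\Pi f$ and $\ddot\xi-(n-2)\dot\xi=\Pi f$. Hence $\mathcal L\omega=f$, that is, $\mathcal N(u)=0$. Moreover $(v,\hat f)$ has norm $o(1)$. Therefore
\begin{equation}\label{final}
\psi\text{ satisfies \eqref{small}}\;,\qquad|u_t|\le o(1)\,\eps^{\lambda-1}\Big(\frac\eps{r+\eps}\Big)^{j-2}\;,\qquad\|u\|_{C^{1,1/2}}\le c\;.
\end{equation}

\medskip\noindent\emph{Step 5: A solution that follows the spiral.}
For an element of $\mathcal S$ and $0\le t<t_*$ define
$$\mathcal W(t):=\int_S\big[\Phi_t(|Du|_H)-w_t(|Du|_H)|u_t|_H^2\big]-\mathcal E_0\;.$$
Multiplying the system by $w_tu_t$ gives the monotonicity formula
\begin{equation}\label{mono}
\mathcal W'=\int_S(\partial_t\Phi_t)(|Du|_H)-(n-p)\int_Sw_t|u_t|^2_H\le-(n-p)\int_Sw_t|u_t|_H^2\;.
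\end{equation}
We also have
\begin{equation}\label{W}
\mathcal W(t)=\eps^E(\kappa\cos\chi+o(1))\;.
\end{equation}
This follows from \eqref{E0}, because $\mathcal W+\mathcal E_0$ differs from $\mathcal E(u(t,\cdot))$ by $o(1)\eps^E$. To see the latter, note that $\varsigma$ and $a$ contribute $O(\eps^{10E})$. By \eqref{final}, $u_t$ changes the integrand by $o(1)\eps^{p(\lambda-1)}$ for $r\le R_0\eps$, and by at most $cr^{p(\lambda-1)}\varrho'^2$ for $r\ge R_0\eps$.

Thus $\mathcal W>0$ where $\cos\chi\ge1/2$, and $\mathcal W<0$ where $\cos\chi\le-1/2$. Let $\chi(t)$ be the continuous determination of \eqref{chi} with $\chi(0)=s$. Let $\mathcal S_\pm$ be the set of fixed points for which
$$\mathcal W(t)<0\quad\text{and}\quad\pm\chi(t)>0\qquad\text{for some }t\in[0,t_*)\;.$$
These sets are relatively open in $\mathcal S$. They are disjoint: once $\mathcal W$ is negative it stays negative, and then $\chi$ cannot pass through $0$. Every fixed point with $s=\pm\pi$ belongs to $\mathcal S_\pm$.

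Suppose that $\mathcal S=\mathcal S_+\cup\mathcal S_-$. Then both sets are compact, and there is a continuous function $\mathsf u$ on $[-\pi,\pi]\times\mathcal X$ equal to $\pm1$ on $\mathcal S_\pm$. Let $[\,\cdot\,]$ denote the nearest point projection of $\R$ onto $[-\pi,\pi]$. By the Schauder--Tychonoff theorem, the map
$$(s,v,\hat f)\mapsto\big([s-\mathsf u(s,v,\hat f)],\ \mathcal J_s(v,\hat f)\big)$$
has a fixed point, which belongs to $\mathcal S$. If it lies in $\mathcal S_\pm$, then $s=\mp\pi$, and so it lies in $\mathcal S_\mp$. This is a contradiction.

There is therefore a fixed point with $\mathcal W\ge0$ on $[0,t_*)$. By \eqref{mono} and \eqref{W} it satisfies
\begin{equation}\label{trapped}
\cos\chi\ge-\frac12\quad\text{on }[0,t_*)\;,\qquad\int_0^{t_*}\!\!\int_Sw_t|u_t|_H^2\le c\,\eps_0^E\;.
\end{equation}

\medskip\noindent\emph{Step 6: The tangent maps.}
We begin with an observation. Let $u_i=\Psi_{\xi_i}+\psi_i$ be weak solutions on $(t_i-1,t_i)\times S$, with $t_i\to\infty$, which satisfy \eqref{tiny}, \eqref{final} and $\eps\le\eps_1$. We claim that
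\begin{equation}\label{obs}
\int_{t_i-1}^{t_i}\!\int_Sw_t|\partial_tu_i|_H^2\to0\quad\Longrightarrow\quad\eps(\xi_i(t_i))\to0\;.
\end{equation}
Otherwise a subsequence of the translates converges in $C^1$ to a $p$-harmonic map that does not depend on $t$. This map has the form $\Psi_\xi+\psi$, with $0<\eps\le\eps_1$ and $\psi$ as in \eqref{small}. That contradicts Lemma \ref{energy}.

By \eqref{lower}, $t_*\ge1/\eps_0-1/\eps_1$. Together with \eqref{trapped} and \eqref{obs}, this shows that for small $\eps_0$ the solution of Step 5 has $t_*=\infty$, for all $\varsigma>0$ and $a\ge0$ satisfying \eqref{tiny}. We fix such an $\eps_0$. None of the bounds depends on $\varsigma$. Letting $\varsigma\to0$, we obtain also for $\varsigma=0$ a weak solution on $(0,\infty)\times S$ with $\eps\le\eps_1$, \eqref{lower}, \eqref{final} and \eqref{trapped}.

In all cases, \eqref{trapped} and \eqref{obs} now give $\eps(t)\to0$. Since $\cos\chi\ge-1/2$, the continuous function $\chi$ is bounded. By \eqref{chi} and $\im\mu\ne0$,
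$$\theta(t)=-\im\mu\,\log\eps(t)+O(1)\to\pm\infty\;.$$
So the set of limit points of $\xi(t)$ is the whole curve $\mathcal Z$. By \eqref{final}, $u-(\phi,\xi(t))$ and its gradient tend to zero uniformly, and $\dot\xi\to0$. Hence the tangent maps of $u$ are exactly the maps
$$X\mapsto(\phi(X/|X|),\xi)\;,\qquad\xi\in\mathcal Z\;,$$
and the convergence is in $C^1_{\rm loc}(\R^n\setminus\{0\})$. These are the maps $\varphi_\theta$.

\medskip\noindent\emph{Step 7: Passage to the sphere, and minimality.}
Let $N:=K+5$, and write points of $\R^N$ as $(v_0,v_1,v_2)\in\R^{K+1}\times\R^2\times\R^2$. We identify $\Sp^K\times\mathbb T^2$ with
$$\mathcal M:=\Sp^{N-1}\cap\{f_1=f_2=0\}\;,\qquad f_i:=|v_i|^2-1/3\;.$$
Let $\pi_{\mathcal M}$ be the retraction onto $\mathcal M$ that rescales the three factors. Near $\mathcal M$ the metric $\pi_{\mathcal M}^*H+df_1^2+df_2^2$ is analytic and makes $\mathcal M$ totally geodesic. With a fixed cut-off function we join it to the round metric, obtaining a smooth metric $\tilde H$ on $\Sp^{N-1}$.

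By Cartan's Theorem B for real analytic manifolds \cite{Ca}, applied to the square of the ideal sheaf $(f_1,f_2)$, there is a global analytic tensor $H'$ that agrees with $\tilde H$ to first order along $\mathcal M$. Thus $\tilde H=H'+\sum f_if_lk_{il}$ with smooth tensors $k_{il}$. We replace the $k_{il}$ by $C^2$-close analytic tensors and call the resulting metric $\mathfrak h$. It is real analytic, it induces $H$ on $\mathcal M$, and $\mathcal M$ is totally geodesic for it. So $u$ solves the Euler--Lagrange system of \eqref{F} in $B_1\setminus\{0\}$.

It remains to fix the parameters so that Lemma \ref{minimal} applies. We take $u_0$ to be the point $(0,0)\in\R^K\times\mathbb T^2$, and $\varpi$ to be the Euclidean norm of the gradient of $(\phi_2,0)\colon S\to\mathcal M$. The choices are made in the following order.
\begin{itemize}
\item Choose $\Lambda$ large, in terms of $N$, of $\Lambda_0$ and of the polynomial $U_2$ of Theorem \ref{flat}. None of these depends on $n$. Then choose $n\ge n_0(N,\Lambda)$ as in Lemma \ref{base}, and then $\delta$.
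\item By \eqref{linkbd}, for small $r_1$ we have $|\phi_2|\le c\delta r^{\lambda_0}$ and $\varpi\ge\delta r^{\lambda_0-1}/c$ on $\{r\le r_1\}$, where $c$ depends only on that polynomial. Fix such an $r_1$, with $r_1^{\lambda_0}$ much smaller than $1/n$, and let $\rho:=\delta r_1^{\lambda_0}$.
\item Choose $b_0$ small, then $\gamma_0$, and then, for each $p$, the number $\eps_1$.
\end{itemize}
By Lemma \ref{base}(a), the metric $\mathfrak h$ then has the required bounds. On the cylinder $u=(\phi_2,\xi)+o(1)$ in $C^1$, with $|\xi|\le2\rho$ and $\dot\xi=o(1)$. Hence \eqref{hyp} holds, and $u$ is a minimizer in $B_1$. Undoing the dilation made for \eqref{tiny} gives the ball $B_R$ and completes the proof.\qed

\end{document}
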